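# Asymptotic completeness in stratified media and waveguides with arbitrary cross-section

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Schrödinger operator on $\mathbb R^d$ with a general background potential, the wave operators are known to be complete if the perturbation decays as $|X|^{-\rho}$ with $\rho>d$. We find the decay that is needed when the background is independent of $n\ge1$ variables and arbitrary in the remaining $m$. In stratified media ($m=1$), completeness holds for every $\rho>1$ under a bound on one longitudinal derivative, and for $\rho>3/2$ without it. For $m\ge2$ the critical exponent is $(d+1)/2$ if $n=1$ and $2$ if $n\ge2$. Above it the wave operators are complete, and below it we construct an additional scattering channel. We also obtain a limiting absorption principle at almost every energy. The proofs combine commutator and trace class estimates.

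## 1 Introduction and main results

We study scattering in media that are invariant under translations in at least one direction. Our goal is to determine how fast a perturbation must decay for the wave operators to be complete, when nothing is assumed about the transverse structure of the medium.

Two classical results frame the question. Let $H_0=-\Delta+V_0$ and $H=H_0+V$ in $L^2(\mathbb R^d)$, with $V(X)=O(|X|^{-\rho})$. The wave operators
$$W^\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}P_{\rm ac}(H_0)$$
are called complete if their ranges equal $\mathcal H_{\rm ac}(H)$. For $V_0=0$ they exist and are complete when $\rho>1$. For an arbitrary bounded $V_0$, the trace class method gives the same conclusion when $\rho>d$ [BY]. Yafaev drew attention to this gap. He asked whether $\rho>1$ suffices for every bounded $V_0$, and expected that it does not [Y2], [Y3, Sec. 2].

Waveguides and stratified media lie between these two cases. Their short-range theory has been developed for special transverse structures, such as bounded cross-sections [T, Sec. 3.1], profiles with limits at infinity [DP, We] (for acoustic operators), and periodic media [GN]. These works use a spectral analysis of $H_0$ away from a small set of thresholds. The method of the weakly conjugate operator [BKM, R] allows general transverse behaviour, but it needs a smallness or sign condition on the perturbation. For a general transverse structure and a large perturbation, we know of no earlier improvement on $\rho>d$.

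The difficulty is that the thresholds may be dense, as they are in a randomly layered medium. The following heuristic count predicts our exponents. With $m$ transverse variables, a ball of radius $R$ carries $O(R^m)$ transverse levels per unit energy. At a typical energy, the slowest open channel therefore has longitudinal kinetic energy about $R^{-m}$. Its sojourn time in the ball is about $R^{1+m/2}$. With two or more longitudinal variables, dispersion limits this time to about $R^2$. A perturbation should be harmless if it is smaller than the inverse sojourn time. A slowly varying one should also be harmless if it is smaller than $R^{-m}$, since it then cannot stop the longitudinal motion.

We turn to the precise setting. Let $m,n\ge1$ and $d:=m+n$. Let $\Sigma\subset\mathbb R^m$ be **any** nonempty open set, and write $X=(y,x)$ for the points of $\Omega:=\Sigma\times\mathbb R^n$. Let $V_0\in L^1_{\rm loc}(\Sigma)$ be real and bounded below, and let $h:=-\Delta_{\rm D}^\Sigma+V_0$ be the form sum with Dirichlet conditions. In $\mathcal H:=L^2(\Omega)$ we set
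$$P:=-i\nabla_x,\qquad H_0:=h+P^2,\qquad H:=H_0+V,\qquad R(z):=(H-z)^{-1}.$$
The operator $H_0$ is purely absolutely continuous, because $P^2$ is. Scalar products are linear in the second argument, $\langle\cdot\rangle:=(1+|\cdot|^2)^{1/2}$, and $\mathbf 1(\cdot)$ is an indicator function. Finally,
$$\rho_*:=\begin{cases}1+m/2&\text{if }m=1\text{ or }n=1,\\ 2&\text{if }m,n\ge2.\end{cases}$$

**Definition 1.1.** A real measurable function $V$ on $\Omega$ is *of order $\rho$* if $|V|\le C\langle X\rangle^{-\rho}$. It is *regular of order $\rho$* if, in addition, it is $C^1$ in $x$ and $\langle x\rangle|\nabla_xV|\le C\langle X\rangle^{-\rho}$.

In Section 2 we reduce completeness to the absence of flux at zero longitudinal momentum. In Section 3 we verify this criterion and obtain our main result.

**Theorem 1.2.** *Let $V=V_1+V_2$, where $V_1$ is regular of order $\rho_1>m$ and $V_2$ is of order $\rho_2>\rho_*$. Then*

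(a) *the wave operators $W^\pm$ exist and are complete;*

(b) *for each $s>\rho_*/2$, the limits $\lim_{\varepsilon\searrow0}\langle X\rangle^{-s}R(\lambda\pm i\varepsilon)\langle X\rangle^{-s}$ exist in norm for almost every $\lambda\in\mathbb R$.*

In particular, regular short-range scattering is complete in every stratified medium and in every dimension. The condition $\rho_1>1$ is optimal there, since the wave operators do not exist for $V_0=0$ and $V=\langle X\rangle^{-1}$ on $\mathbb R^d$ [Y3, Sec. 3]. In Section 4 we prove optimality for $m\ge2$.

**Theorem 1.3.** *Let $m\ge2$, $n\ge1$, $1<\rho<\rho_*$ and $\Sigma=\mathbb R^m$. There are a bounded $V_0\in C^\infty(\mathbb R^m)$ and a $V\in C^\infty(\mathbb R^d)$, regular of order $\rho$, such that $W^\pm$ exist and are not complete.*

The infimum of the orders that guarantee completeness for all cross-sections is therefore as follows.

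| | regular $V$ | general $V$ |
|---|---|---|
| $m=1$ | $1$ | between $1$ and $3/2$ |
| $m\ge2$, $n=1$ | $(d+1)/2$ | $(d+1)/2$ |
| $m\ge2$, $n\ge2$ | $2$ | $2$ |

**Remark 1.4.** We do not decide the case of non-regular perturbations with $m=1$ and $1<\rho\le3/2$. We also make no claim about the endpoint $\rho=\rho_*$ or about the singular spectrum of $H$.

Several of our tools are known. Section 2 uses the method of Enss [E]. Section 3 uses a conjugate operator in the sense of Mourre [M] that acts only on the longitudinal variables, as in [BKM, T]. Commutators with bounded functions of the conjugate operator appear in [G, So], and our norm is of Agmon–Hörmander type [AH]. The main new step is Proposition 3.4, where an almost everywhere resolvent bound for $h$ compensates for the degeneracy of the commutator at $P=0$. The trapping mechanism of Section 4, a weakly bound state in a slowly changing well, goes back to Yafaev [Y1].

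## 2 General criterion for completeness

### 2.1 Preliminaries

In this section $V$ is of order $\rho>1$. After adding a constant, we may assume in Sections 2 and 3 that $V_0\ge0$. Then $\mathcal D(H)=\mathcal D(h)\cap\mathcal D(P^2)$. Both $H$ and $H_0$ commute with complex conjugation, so it suffices to treat $W^+$ and $\operatorname{Im}z>0$.

Fix $\chi\in C_0^\infty(\mathbb R^n;[0,1])$ with $\chi(\xi)=1$ for $|\xi|\le1$ and $\chi(\xi)=0$ for $|\xi|\ge2$. We use the same letter for such a function in other dimensions. Put $\chi_c:=\chi(P/c)$, where $c$ is always an integer power of $2$.

We need three standard facts.

- **(F1)** The kernels of $e^{-h}$, $e^{-H_0}$ and $e^{-H}$ are bounded by a constant times the free heat kernel of the same dimension. This follows from the Feynman–Kac formula.
- **(F2)** If $B$ is selfadjoint and $K_1,K_2$ are Hilbert–Schmidt, then $K_1(B-\lambda-i\varepsilon)^{-1}K_2$ converges in Hilbert–Schmidt norm as $\varepsilon\searrow0$, for almost every $\lambda$. See [BE] or [Y3, Sec. 1].
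- **(F3)** The operator $|P|^{-\alpha}|x|^{-\alpha}$ is bounded in $L^2(\mathbb R^n)$ if $0<\alpha<n/2$ [He].

**Lemma 2.1.** *Let $\sigma>m/2$ and $N>d/2$. For almost every $\lambda$, the operators*
$$\langle y\rangle^{-\sigma}(h-\lambda-i\varepsilon)^{-1}\langle y\rangle^{-\sigma}\qquad\text{and}\qquad\langle X\rangle^{-N}R(\lambda+i\varepsilon)\langle X\rangle^{-N}$$
*converge in norm as $\varepsilon\searrow0$. In particular, they are bounded uniformly in $\varepsilon>0$.*

*Proof.* By (F1), $\langle y\rangle^{-\sigma}\mathbf 1(h\le\Lambda)$ is Hilbert–Schmidt in $L^2(\Sigma)$ for each $\Lambda$. Apply (F2) to the part of the resolvent with $h\le\Lambda$. The other part is analytic near each $\lambda<\Lambda$. The argument for $H$ is the same. ∎

### 2.2 Completeness criterion

**Lemma 2.2.** *The wave operators exist. If $\psi\in\mathcal H_{\rm ac}(H)$ is orthogonal to $\operatorname{Ran}W^+$, then $\|(1-\chi_c)e^{-itH}\psi\|\to0$ as $t\to+\infty$, for every $c$.*

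*Proof.* Let $\omega\in\mathbb R^n$ be a unit vector and $v>0$. Let $\varphi\in C_0^\infty(\mathbb R^n)$ be real and supported in $\{\omega\cdot\xi\ge v\}$. Set
$$\Pi_\pm:=e^{-h}\varphi(P)\mathbf 1(\pm\omega\cdot x\ge0).$$
By non-stationary phase, the convolution kernel of $e^{-itP^2}\varphi(P)$ is $O((|x|+|t|)^{-\infty})$ in the region $\pm t\ge1$, $\pm\omega\cdot x\le v|t|$. Splitting the weight at $|x|=v|t|$, we get
$$\|\langle x\rangle^{-\rho}e^{-itH_0}\Pi_\pm\|\le C\langle t\rangle^{-\rho},\qquad\pm t\ge0.\tag{2.1}$$
For either sign, the ranges of all these $\Pi_\pm$ span a dense subspace, since a nonzero function with compactly supported Fourier transform cannot vanish on a half-space. Hence $W^\pm$ exist by Cook's argument, and
$$(W^\pm-1)\Pi_\pm=i\int_0^{\pm\infty}e^{itH}Ve^{-itH_0}\Pi_\pm\,dt .$$
This integral converges in norm. It is compact because $Ve^{-H_0}$ is compact by (F1).

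The vectors $\psi_t:=e^{-itH}\psi$ tend weakly to $0$, so $\|\Pi_\pm^*\psi_t-\Pi_\pm^*(W^\pm)^*\psi_t\|\to0$. Now $(W^+)^*\psi_t=0$. Also $\Pi_-^*(W^-)^*\psi_t=\Pi_-^*e^{-itH_0}(W^-)^*\psi\to0$, by the adjoint of (2.1) and density. Adding the two signs gives $e^{-h}\varphi(P)\psi_t\to0$.

By a partition of unity, $\mathbf 1(H_0\le\Lambda)(1-\chi_c)$ is a finite sum of operators $e^{-h}\varphi(P)$, multiplied on the left by the bounded operator $\mathbf 1(H_0\le\Lambda)e^h$. It remains to note that $\sup_t\|\mathbf 1(H_0>\Lambda)\psi_t\|\to0$ as $\Lambda\to\infty$. This is clear for vectors in $\mathcal D(H)$, and follows for all vectors by density. ∎

**Proposition 2.3.** *Suppose that, for each $f$ in a dense subset of $\mathcal H$,*
$$\Delta_c(\lambda):=\sup_{0<\varepsilon\le1}\varepsilon\|\chi_cR(\lambda+i\varepsilon)f\|^2\longrightarrow0\qquad(c\to0)$$
*for almost every $\lambda$. Then $W^\pm$ are complete.*

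*Proof.* Let $\psi$ be as in Lemma 2.2. For each $c$ we have $\langle\psi,f\rangle=\lim_{t\to\infty}\langle e^{-itH}\psi,\chi_ce^{-itH}f\rangle$. Taking Abel means and using Plancherel's theorem, we obtain
$$\langle\psi,f\rangle=\lim_{\varepsilon\searrow0}\frac\varepsilon\pi\int_{\mathbb R}\langle R(\lambda+i\varepsilon)\psi,\chi_cR(\lambda+i\varepsilon)f\rangle\,d\lambda .$$
The spectral measure $\mu_\psi$ is absolutely continuous, so $\frac\varepsilon\pi\|R(\lambda+i\varepsilon)\psi\|^2$ converges to its density in $L^1(d\lambda)$.

Given $\delta>0$, Egorov's theorem provides a bounded Borel set $K$ with $\mu_\psi(\mathbb R\setminus K)\le\delta^2$ on which $\Delta_c\to0$ uniformly. The Cauchy–Schwarz inequality, applied on $K$ and on its complement, gives
$$|\langle\psi,f\rangle|\le\|\psi\|\Big(\int_K\Delta_c\,d\lambda\Big)^{1/2}+\delta\|f\|.$$
Let $c\to0$ and then $\delta\to0$. Then $\psi$ is orthogonal to a dense set, so $\psi=0$. ∎

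## 3 Scattering above the critical decay

### 3.1 Weighted estimates

Let $V$ and $s$ be as in Theorem 1.2. We use parameters $\sigma>m/2$, $\theta\in(0,1)$ and $\mu$ subject to

- **(I)** $\mu>1/2$ and $\theta>1/2$, if $m=1$ or $n=1$;
- **(II)** $\mu>1$, if $m,n\ge2$.

Put
$$w:=\langle y\rangle^{-\sigma},\qquad G:=\langle x\rangle^{-\mu}w^\theta .$$
As the parameters approach their lower bounds, $2\sigma\to m$ and $2(\mu+\theta\sigma)\to\rho_*$. We can therefore fix them, together with some $\eta\in(0,1/2)$, so that
$$|V_1|+\langle x\rangle|\nabla_xV_1|\le C\langle X\rangle^{-2\eta}w^2,\qquad|V_2|\le C\langle X\rangle^{-\eta}G^2,\qquad\langle X\rangle^{-s}\le\langle X\rangle^{-\eta}G.\tag{3.1}$$
Fix also $N>\max\{2,\,d/2,\,\mu+\sigma\}$ and set $\tau_0:=2N$. We call $\lambda$ *admissible* if the conclusion of Lemma 2.1 holds for these $\sigma$ and $N$.

Let $A:=\frac12(x\cdot P+P\cdot x)$ and $r_\tau:=(A-i\tau)^{-1}$ for real $\tau\ne0$. The operator $A$ generates the dilations in $x$, and it commutes with $h$ and $w$. For $\tau>0$,
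$$r_{\pm\tau}=\pm i\int_0^\infty e^{-\tau t}e^{\mp itA}\,dt .$$
A dilation by $e^{\pm t}$ changes the weights $G^{-1}$ and $\langle X\rangle^{-N}$, and the graph norm of $H_0$, by a factor of at most $e^{Nt}$. Consequently, for $|\tau|\ge\tau_0$, the operator $r_\tau$ preserves $\mathcal D(H_0)$ and
$$\|G^{-1}r_\tau G\|\le\frac2{|\tau|},\qquad\|\langle X\rangle^{-N}r_\tau\langle X\rangle^N\|\le\frac2{|\tau|}.\tag{3.2}$$
The relation $P_jA=(A-i)P_j$ gives
$$P_jr_\tau=r_{\tau+1}P_j\quad\text{on }\mathcal D(|P|),\qquad|\tau|>1.\tag{3.3}$$

For $u\in\mathcal D(|P|)$ we define the finite quantity
$$\|u\|_*:=\sup_{\tau\ge\tau_0}\tau^{1/2}\big(\|r_\tau wu\|+\|r_\tau Pu\|\big).$$
By (3.3) and the spectral theorem,
$$\|wr_\tau u\|+\|Pr_\tau u\|\le2|\tau|^{-1/2}\|u\|_*,\qquad|\tau|\ge\tau_0.\tag{3.4}$$

**Lemma 3.1.** *There is $\kappa>0$ such that $\|Gu\|\le C\|u\|_*$ and $\|G\chi_cu\|\le Cc^\kappa\|u\|_*$ for all $c\le1$.*

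*Proof.* Let $\pi_c:=\chi_c-\chi_{c/2}$, which is supported in $c/2\le|P|\le2c$. For $L\ge1$ put $\mathbf 1_L:=\mathbf 1(|x|\le L)$, $\tau:=\tau_0+Lc$ and $v:=r_\tau u$. Then
$$\pi_cu=\pi_c(A-i\tau)v=x\cdot P\,\pi_cv+b(P)v,$$
where $b$ is supported in the same annulus and $|b|\le C\tau$. A Hilbert–Schmidt estimate in $x$ gives
$$\|\mathbf 1_L\mathbf 1(|P|\le2c)\|\le C\min\{1,(Lc)^{n/2}\}.$$
For $\theta'\in\{0,\theta\}$, Hölder's inequality gives
$$\|w^{\theta'}\mathbf 1(|P|\ge c/2)v\|\le\|wv\|^{\theta'}\big(2c^{-1}\|Pv\|\big)^{1-\theta'}.$$
Together with (3.4), these bounds yield
$$\|\mathbf 1_Lw^{\theta'}\pi_cu\|\le C(1+Lc)^{1/2}\min\{1,(Lc)^{n/2}\}\,c^{\theta'-1}\|u\|_* .$$
The factor $(1+Lc)^{1/2}\min\{1,(Lc)^{n/2}\}$ is at most $C(Lc)^{1/2}$. If $n\ge2$, it is also at most $CLc$.

For $c>1$ take $\theta'=0$, which gives the bound $CL^{1/2}c^{-1/2}\|u\|_*$. For $c\le1$ take $\theta'=\theta$. This gives $CL^{1/2}c^{\theta-1/2}\|u\|_*$ in case (I) and $CLc^\theta\|u\|_*$ in case (II). Multiplying by $L^{-\mu}$ and summing over dyadic $L$, we find
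$$\|G\pi_cu\|\le C\min\{c,c^{-1}\}^\kappa\|u\|_*$$
for some $\kappa>0$. Summation over $c$ proves both claims. ∎

The next lemma transfers the resolvent bound for $h$ to the waveguide.

**Lemma 3.2.** *Let $\lambda$ be admissible and $T:=(h-\lambda-i\varepsilon-iP^2)^{-1}$. Then $wTw$, $wTP_j$ and $wTG$ are bounded uniformly in $\varepsilon>0$.*

*Proof.* After a Fourier transformation in $x$, the operator $T$ has fibres $T_\xi=(h-\lambda-i(\varepsilon+|\xi|^2))^{-1}$. Admissibility gives $\|wT_\xi w\|\le C$. Hence
$$\|wT_\xi\|^2=(\varepsilon+|\xi|^2)^{-1}\|w(\operatorname{Im}T_\xi)w\|\le C|\xi|^{-2}.$$
This proves the first two claims. By Hölder's inequality,
$$\|wT_\xi w^\theta\|=\|w^\theta T_\xi^*w\|\le\|wT_\xi^*w\|^\theta\|T_\xi^*w\|^{1-\theta}\le C|\xi|^{\theta-1}.$$
In both cases (I) and (II) we have $1-\theta<\min\{n/2,\mu\}$. So $|P|^{\theta-1}\langle x\rangle^{-\mu}$ is bounded by (F3), which gives the third claim. ∎

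The following commutator estimate is proved in the appendix.

**Lemma 3.3.** *For $c\le1$ one has $|\langle u,[V_1,\chi_c]u\rangle|\le Cc^\eta\|u\|_*^2$.*

### 3.2 A priori estimate

**Proposition 3.4.** *Let $\lambda$ be admissible. There is a constant $C$ with the following property. If $0<\varepsilon\le1$, $z=\lambda+i\varepsilon$, $f\in G\mathcal H$ and $u=R(z)f$, then*
$$\|u\|_*\le CD,\qquad\text{where}\quad D:=\|G^{-1}f\|+\|\langle X\rangle^{-N}u\|.$$

*Proof.* Call a nonnegative quantity *negligible* if, for each $\delta>0$, it is at most $\delta\|u\|_*+C_\delta D$ with $C_\delta$ independent of $f$ and $\varepsilon$. Since $\|u\|_*$ is finite, it suffices to prove that $\|u\|_*$ is negligible.

(i) Put $H_1:=H_0+V_1$ and $g:=f-V_2u$, so that $(H_1-z)u=g$. Use (3.1) and split space at $\langle X\rangle=L$. This gives
$$\|G^{-1}g\|\le\|G^{-1}f\|+CL^{-\eta}\|Gu\|+CL^N\|\langle X\rangle^{-N}u\|.$$
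By Lemma 3.1, $\|G^{-1}g\|$ is negligible.

(ii) The same splitting, combined with (3.2) and (3.4), gives for $|\tau|\ge\tau_0$
$$\|\langle X\rangle^{-\eta}wr_\tau u\|\le2L^{-\eta}|\tau|^{-1/2}\|u\|_*+2L^N|\tau|^{-1}D.$$
Choose $L=L_0|\tau|^{1/(4N)}$ with $L_0$ large. We conclude that
$$Y:=\sup_{|\tau|\ge\tau_0}|\tau|^{\frac12+\frac\eta{4N}}\|\langle X\rangle^{-\eta}wr_\tau u\|$$
is negligible.

(iii) We next estimate $Pu$. For $\tau\ge\tau_0$ let $F(a):=\arctan(a/\tau)$. As a strongly convergent improper integral,
$$F(A)=\tfrac12\int_\tau^\infty(r_t+r_{-t})\,dt .$$
The function $F$ is bounded on $|\operatorname{Im}a|\le1$, uniformly in $\tau$. By (3.3) we have $P_jF(A)=F(A-i)P_j$, and so $\|F(A)u\|_*\le C\|u\|_*$. For real $a$,
$$-2\operatorname{Im}F(a-i)=\tfrac12\log\frac{a^2+(\tau+1)^2}{a^2+(\tau-1)^2}\ge\frac{2\tau}{a^2+(\tau+1)^2}\ge\frac\tau{a^2+\tau^2}.$$
Therefore
$$\tau\|r_\tau Pu\|^2\le-2\operatorname{Im}\langle P^2u,F(A)u\rangle.$$
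Substitute $P^2u=g+zu-hu-V_1u$. The number $\langle hu,F(A)u\rangle$ is real, so
$$\tau\|r_\tau Pu\|^2\le2|\langle g,F(A)u\rangle|+\pi\varepsilon\|u\|^2+|\langle u,[V_1,F(A)]u\rangle|.$$
Since $\varepsilon\|u\|^2=|\operatorname{Im}\langle g,u\rangle|$, Lemma 3.1 bounds the first two terms by $C\|G^{-1}g\|\,\|u\|_*$. For the third term we use $[V_1,r_t]=-ir_t(x\cdot\nabla_xV_1)r_t$, $r_t^*=r_{-t}$ and (3.1):
$$|\langle u,[V_1,F(A)]u\rangle|\le C\int_\tau^\infty\|\langle X\rangle^{-\eta}wr_tu\|\,\|\langle X\rangle^{-\eta}wr_{-t}u\|\,dt\le CY^2.$$
By (i) and (ii), the quantity $M:=\sup_{\tau\ge\tau_0}\tau^{1/2}\|r_\tau Pu\|$ is negligible.

(iv) It remains to estimate $wu$. Let $\tau\ge\tau_0$ and $v:=r_\tau u\in\mathcal D(H_0)$. Since $[A,H_1]=i(2P^2-x\cdot\nabla_xV_1)$, we have
$$(H_1-z)v=r_\tau g+ir_\tau(2P^2-x\cdot\nabla_xV_1)v.$$
Using (3.3), we rewrite this as
$$(h-z-iP^2)v=r_\tau g-\big(V_1+ir_\tau(x\cdot\nabla_xV_1)\big)v+\sum_jP_j(2ir_{\tau-1}-1-i)P_jv .$$
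Apply $wT$ to both sides. Lemma 3.2, together with (3.1)–(3.3), gives
$$\|wv\|\le C\big(\|G^{-1}r_\tau g\|+\|\langle X\rangle^{-\eta}wv\|+\|Pv\|\big)\le C\tau^{-1/2}\big(\|G^{-1}g\|+Y+M\big).$$
Hence $\|u\|_*\le C(\|G^{-1}g\|+Y+M)$, which is negligible. ∎

### 3.3 Completeness theorem

*Proof of Theorem 1.2.* Let $\lambda$ be admissible and $z=\lambda+i\varepsilon$. All constants below are uniform in $\varepsilon\in(0,1]$.

Apply Proposition 3.4 to $f\in\langle X\rangle^{-N}\mathcal H\subset G\mathcal H$. With Lemmas 2.1 and 3.1, this gives $\|GR(z)\langle X\rangle^{-N}\|\le C$. Taking the adjoint and the complex conjugate, we get $\|\langle X\rangle^{-N}R(z)G\|\le C$. A second application of Proposition 3.4 now gives
$$\|R(z)f\|_*\le C\|G^{-1}f\|,\qquad f\in G\mathcal H.\tag{3.5}$$

In particular $\|GR(z)G\|\le C$. By (3.1), the function $\langle X\rangle^{-s}G^{-1}$ is a uniform limit of bounded functions with bounded support. Between two such functions, $R(z)$ converges in norm by Lemma 2.1. This proves (b).

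For (a), let $f\in G\mathcal H$, $u:=R(z)f$ and $g:=f-V_2u$. Take the imaginary part of $\langle\chi_cu,(H_1-z)u\rangle=\langle\chi_cu,g\rangle$. Since $\chi_c$ commutes with $H_0$, we obtain
$$\varepsilon\|\chi_cu\|^2\le\varepsilon\langle u,\chi_cu\rangle\le\|G\chi_cu\|\,\|G^{-1}g\|+\tfrac12|\langle u,[V_1,\chi_c]u\rangle|.$$
By Lemma 3.1, Lemma 3.3 and (3.5), the right-hand side is at most $C(c^\kappa+c^\eta)\|G^{-1}f\|^2$. Almost every $\lambda$ is admissible and $G\mathcal H$ is dense, so Proposition 2.3 applies. ∎

## 4 Scattering below the critical decay

We now prove Theorem 1.3. The potential $V_0$ will be a valley that winds through $\mathbb R^m$, so that a wave running along it leaves the origin slowly. The potential $V$ will confine this wave in the $x$ directions. The auxiliary notation of Section 3 is no longer in force.

Fix $\beta\in(0,1/2)$, to be taken small, and set
$$\delta:=\frac\beta{m+\beta}<\frac15,\qquad a:=\frac{1+\beta}{m+\beta},\qquad b:=\frac12-\frac\delta4 .$$

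### 4.1 A slowly escaping mode

The proof of the next lemma is in the appendix.

**Lemma 4.1.** *There is a smooth unit speed curve $\gamma:[1,\infty)\to\mathbb R^m$ such that $|\gamma(s)|\asymp s^a$ and $|\gamma^{(l)}(s)|\le C_ls^{-(l-1)\delta}$ for $l\ge1$. For some $c_0>0$, its normal discs of radius $c_0s^\delta$ are pairwise disjoint.*

Choose an orthonormal normal frame $e_1,\dots,e_{m-1}$ with $e_j'=-\kappa_j\gamma'$, where $\kappa_j:=\gamma''\cdot e_j$. Then $\kappa^{(l)}=O(s^{-(l+1)\delta})$. For $s_0$ large, the formula $y=\gamma(s)+\sum_jq_je_j(s)$ defines coordinates on the tube $\{s>s_0,\ |q|<5s^{\delta/2}\}$. On this tube $|\kappa\cdot q|\le1/2$, and the Euclidean metric is $(1-\kappa\cdot q)^2ds^2+dq^2$.

Let $U\in C_0^\infty(\{|q|<1\})$ be real and such that $h_\perp:=-\Delta_q+U$ has a negative lowest eigenvalue $\nu$. Let $\phi$ be a normalized real ground state. It lies in the Schwartz space $\mathscr S$, and $(h_\perp-\nu)^{-1}$ maps $\mathscr S\cap\phi^\perp$ continuously into itself. Both facts follow from elliptic regularity, since $U$ has compact support and $-\Delta_q-\nu$ is invertible on $\mathscr S$.

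Let $\vartheta$ be smooth and real, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We define
$$V_0:=\vartheta(s-s_0)U(q)$$
in the tube, and $V_0:=0$ elsewhere. This function is smooth and bounded.

For $\lambda\in I:=[\nu+1,\nu+2]$ put $k:=\sqrt{\lambda-\nu}$. Let $\Gamma^j$ be the class of smooth functions of $(s,\lambda)$, defined for large $s$ and with values in $\mathbb C$ or $\mathscr S$, whose derivatives $\partial_s^l\partial_\lambda^{l'}$ are $O(s^{-(j+l)\delta})$ in every seminorm.

**Lemma 4.2.** *There are a smooth real function $S(s,\lambda)$ with $\partial_sS\in k+\Gamma^1$, and an amplitude $g\in\phi+\Gamma^1$ supported in $|q|\le2s^{\delta/2}$, such that*
$$e^{-iS}(h-\lambda)e^{iS}g\in\Gamma^j\qquad\text{for some }j\ge2/\delta .$$

*Proof.* Set $J:=1-\chi\big(q/(2s^{\delta/2})\big)\kappa\cdot q$. For large $s$ and $|q|\le2s^{\delta/2}$, the operator $h$ acts as
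$$\tilde h:=-J^{-1}\partial_sJ^{-1}\partial_s-J^{-1}\nabla_q\cdot J\nabla_q+U.$$
We first work with $\tilde h$, for all $q\in\mathbb R^{m-1}$, and allow $S$ to be complex. With $\omega:=\partial_sS$, the remainder $r:=e^{-iS}(\tilde h-\lambda)e^{iS}g$ is
$$r=\big[J^{-1}(\omega-i\partial_s)\big]^2g-J^{-1}\nabla_q\cdot J\nabla_qg+(U-\lambda)g .$$
Both $\partial_s$ and multiplication by $J^{\pm1}-1$ map $\mathscr S$-valued functions of class $\Gamma^j$ into $\Gamma^{j+1}$. So $r\in\Gamma^1$ for $(\omega,g)=(k,\phi)$.

Suppose that $r\in\Gamma^j$ with $j\ge1$. Adding $\omega_j,g_j\in\Gamma^j$ to $\omega,g$ changes $r$ by $2k\omega_j\phi+(h_\perp-\nu)g_j$, modulo $\Gamma^{j+1}$. The choice
$$\omega_j:=-\frac{\langle\phi,r\rangle}{2k},\qquad g_j:=-(h_\perp-\nu)^{-1}\big(r-\langle\phi,r\rangle\phi\big)$$
therefore gives a remainder in $\Gamma^{j+1}$. We stop when $r\in\Gamma^j$ with $j\delta\ge2$.

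To make the phase real, consider the current
$$\iota:=\operatorname{Re}\int J^{-1}\bar g\,(\omega-i\partial_s)g\,dq\in k+\Gamma^1 .$$
Integration by parts in $q$ gives
$$\partial_s\big(e^{-2\operatorname{Im}S}\iota\big)=-e^{-2\operatorname{Im}S}\operatorname{Im}\int J\bar g\,r\,dq .$$
Hence $2\operatorname{Im}\omega=\partial_s\log\iota+r_1$ with $r_1\in\Gamma^j$. We may choose the constant of integration so that
$$2\operatorname{Im}S=\log(\iota/k)-\int_s^\infty r_1\,ds'\in\Gamma^1,$$
and then absorb $e^{-\operatorname{Im}S}$ into $g$. Finally we multiply $g$ by $\chi(q/s^{\delta/2})$. This changes $g$ by an element of $\bigcap_j\Gamma^j$. ∎

### 4.2 The longitudinal trap

We choose real functions $Q_s,\zeta_s$ on $\mathbb R^n$ that satisfy
$$(-\Delta+Q_s+1)\zeta_s=0.\tag{4.1}$$

*Case $\rho_*=2$.* Take a fixed $Q_s=Q\in C_0^\infty(\mathbb R^n)$ such that $-1$ is an eigenvalue of $-\Delta+Q$. Let $\zeta_s=\zeta\in\mathscr S$ be a normalized eigenfunction.

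*Case $n=1$, $m\ge3$.* Let $\Lambda\in C^\infty(\mathbb R)$ be real with $\Lambda(z)=|z|$ for $|z|\ge1$. Put $\alpha:=s^{1/m-b}$, so that $\alpha\le s^{-\delta/2}$, and set
$$\zeta_s(z):=e^{-\alpha\Lambda(z/\alpha)},\qquad Q_s(z):=\Lambda'(z/\alpha)^2-1-\alpha^{-1}\Lambda''(z/\alpha).$$
For $|z|\ge\alpha$ we have $\zeta_s=e^{-|z|}$ and $Q_s=0$.

In both cases $\|\zeta_s\|\to1$ and $\|\nabla\zeta_s\|=O(1)$. Moreover, for all $N,j\ge0$ and $l\ge1$,
$$\|\langle z\rangle^N(z\cdot\nabla)^j\zeta_s\|=O(1),\qquad\|\langle z\rangle^N(z\cdot\nabla)^j(s\partial_s)^l\zeta_s\|=O(s^{-\delta/2}).\tag{4.2}$$

For $y$ in the tube we define
$$V(y,x):=\vartheta(s-s_0)\,\chi\big(q/(2s^{\delta/2})\big)\,s^{-2b}Q_s(x/s^b),$$
and we set $V:=0$ elsewhere. This function is smooth. On its support we have the following bounds.

- In the first case, $\langle X\rangle\le Cs^{\max\{a,b\}}$ and $|V|+\langle x\rangle|\nabla_xV|\le Cs^{-2b}$.
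- In the second case, $\langle X\rangle\le Cs^a$ and $|V|+\langle x\rangle|\nabla_xV|\le Cs^{-b-1/m}$.

Thus $V$ is regular of order $2b/\max\{a,b\}$ in the first case, and of order $(b+1/m)/a$ in the second. In each case the order tends to $\rho_*$ as $\beta\to0$. We fix $\beta$ so that it exceeds $\rho$.

Now put
$$\Xi:=\frac{s^{1-2b}}{2k(1-2b)},\qquad Z:=s^{-nb/2}\,e^{i\Xi+ikb|x|^2/(2s)}\,\zeta_s(x/s^b),\qquad\Theta:=S+\Xi.$$
With $s_1$ large, we define
$$\Psi_\lambda:=\vartheta(s-s_1)\,e^{iS}g\,Z.$$
For a function of $(s,\lambda)$ with values in $L^2(dq\,dx)$ or $L^2(dx)$, the notation $\mathcal O(s^{-p})$ means that the function and each of its $\lambda$-derivatives have norm $O(s^{-p})$, uniformly on $I$.

**Lemma 4.3.** *One has $\Psi_\lambda=e^{i\Theta}\mathcal A$ and $(H-\lambda)\Psi_\lambda=e^{i\Theta}\mathcal R$, where*
$$\mathcal R=\mathcal O(s^{-1-\delta/2}),\qquad P\mathcal A=\mathcal O(s^{-b}),\qquad\mathcal A=\phi(q)\,s^{-nb/2}\zeta_s(x/s^b)+\mathcal O(s^{-\delta/2}).$$

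*Proof.* Write $z=x/s^b$. The last two claims follow from Lemma 4.2, the bounds on $\zeta_s$, and the identity $|x|^2/s=s^{-\delta/2}|z|^2$.

Direct differentiation and (4.1) give
$$\big(-2ik\partial_s+P^2+s^{-2b}Q_s(z)\big)Z=s^{-nb/2}e^{i\Xi+ikb|x|^2/(2s)}\Big[k^2b(b-1)s^{2b-2}|z|^2\zeta_s-2ik\,\partial_s\zeta_s\Big](z).$$
By (4.2), the right-hand side is $e^{i\Xi}\mathcal O(s^{-1-\delta/2})$. Likewise $\partial_s^lZ=e^{i\Xi}\mathcal O(s^{-2bl})$ for $l=1,2$.

Put $\Phi:=e^{iS}g$. For large $s$ we have $V=s^{-2b}Q_s(z)$ on the support of $\Phi$, and
$$(H-\lambda)(\Phi Z)=Z(h-\lambda)\Phi+\Phi\,(-2ik\partial_s+P^2+V)Z-2\big(J^{-2}\partial_s\Phi-ik\Phi\big)\partial_sZ-\Phi\,(J^{-1}\partial_s)^2Z .$$
Note that $J^{-2}\partial_s\Phi-ik\Phi\in e^{iS}\Gamma^1$. After removal of the factor $e^{i\Theta}$, the four terms are therefore
$$\mathcal O(s^{-2}),\qquad\mathcal O(s^{-1-\delta/2}),\qquad\mathcal O(s^{-\delta-2b}),\qquad\mathcal O(s^{-4b})+\mathcal O(s^{-\delta-2b}).$$
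Since $\delta+2b=1+\delta/2\le4b$, the first claim follows. ∎

### 4.3 Non-completeness theorem

*Proof of Theorem 1.3.* The wave operators exist by Lemma 2.2. For $f\in C_0^\infty(\operatorname{int}I)$ and an amplitude $\mathcal B(s,\lambda)$, set
$$\mathcal I_t[\mathcal B](s):=\int_Ie^{i(\Theta(s,\lambda)-t\lambda)}\mathcal B(s,\lambda)f(\lambda)\,d\lambda,\qquad s\ge s_1.$$

(i) We claim that, for $0\le p\le3/2$,
$$\mathcal B=\mathcal O(s^{-p})\quad\Longrightarrow\quad\|\mathcal I_t[\mathcal B]\|_{L^2(ds\,dq\,dx)}=O(t^{-p})\quad\text{as }t\to+\infty.\tag{4.3}$$
Every $\lambda$-derivative of $\Theta-sk$ is $o(s)$, and $1\le k\le\sqrt2$. For large $t$ and $s\notin[t,4t]$, it follows that $|\partial_\lambda\Theta-t|\ge C^{-1}(s+t)$. Two integrations by parts then bound the integral by $C(s+t)^{-2}$, whose norm in $L^2(ds)$ is $O(t^{-3/2})$. For $s\in[t,4t]$ we have $|\partial_\lambda^2\Theta|\ge C^{-1}t$. Van der Corput's lemma then bounds the integral by $Ct^{-1/2-p}$. This proves (4.3).

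(ii) Let
$$\psi_t:=\mathcal I_t[\mathcal A]=\int_Ie^{-it\lambda}\Psi_\lambda f(\lambda)\,d\lambda.$$
The volume element is $J\,ds\,dq\,dx$, and $J=1+O(s^{-\delta/2})$. The estimates in (i) show that, for large $t$, the function $t\mapsto\psi_t$ is $C^1$ in $\mathcal H$ and takes values in $\mathcal D(H)$. By Lemma 4.3 and (4.3),
$$\|(H-i\partial_t)\psi_t\|=O(t^{-1-\delta/2}),\qquad\|P\psi_t\|=O(t^{-b}).\tag{4.4}$$
Hence the limit $\mathcal Wf:=\lim_{t\to\infty}e^{itH}\psi_t$ exists. It satisfies $e^{-itH}\mathcal Wf=\mathcal W(e^{-it\lambda}f)$.

To compute its norm, we may replace $\mathcal A$ by its $\lambda$-independent leading term and restrict to $s\in[t,4t]$, again by (i). The stationary phase formula gives, uniformly in this range,
$$\Big|\int_Ie^{i(\Theta-t\lambda)}f\,d\lambda\Big|^2=\frac{8\pi k^3}s\,|f(\nu+k^2)|^2\Big|_{k=s/(2t)}+o(t^{-1}).$$
Integrating in $s$, we find
$$\|\mathcal Wf\|^2=4\pi\int_Ik\,|f(\lambda)|^2\,d\lambda .$$
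By polarization and the intertwining relation, the spectral measure of $\mathcal Wf$ for $H$ is $4\pi k|f|^2d\lambda$. So $\mathcal Wf$ is a nonzero vector of $\mathcal H_{\rm ac}(H)$ whenever $f\ne0$.

(iii) For $\varphi$ in the dense set $\mathcal D(|P|^{-1})$, (4.4) gives
$$|\langle W^+\varphi,\mathcal Wf\rangle|=\lim_{t\to\infty}|\langle e^{-itH_0}\varphi,\psi_t\rangle|\le\||P|^{-1}\varphi\|\lim_{t\to\infty}\|P\psi_t\|=0 .$$
Thus $\mathcal Wf$ is orthogonal to $\operatorname{Ran}W^+$, and $W^+$ is not complete. By complex conjugation, neither is $W^-$. ∎

## Appendix

*Proof of Lemma 3.3.* A dyadic partition of unity in $x$ gives a uniformly convergent sum $V_1=\sum_LU_L$ over $L=1,2,4,\dots$. Here $U_L$ is supported in $|x|\le2L$ and, by (3.1),
$$|U_L|+L|\nabla_xU_L|\le CL^{-2\eta}w^2 .$$
Fix $L$ and put $l:=Lc$ and $\tau:=\tau_0+l$. We claim that, for each $y$,
$$\big\|(A+i\tau)[U_L(y,\cdot),\chi_c](A-i\tau)\big\|_{L^2(\mathbb R^n)\to L^2(\mathbb R^n)}\le C\tau\,l^\eta L^{-2\eta}w(y)^2.\tag{A.1}$$

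Dilations commute with $A$. After rescaling $x$ and dividing by $L^{-2\eta}w(y)^2$, we may therefore consider $[U,\chi(P)]$, where $U$ is supported in $|x|\le2l$ and $|U|+l|\nabla U|\le C$. The kernel of this commutator is $(U(x)-U(x'))K(x-x')$ with $K\in\mathscr S$. On its support,
$$|x|+|x'|\le C\tau\langle x-x'\rangle,\qquad|U(x)-U(x')|\le C\tau^{-1}\langle x-x'\rangle,\qquad|x\cdot\nabla U(x)|+|x'\cdot\nabla U(x')|\le C .$$
The two factors $A\pm i\tau$ act on the kernel through $x\cdot\nabla_x$, $x'\cdot\nabla_{x'}$ and constants of size $O(\tau)$. No second derivative of $U$ occurs, because the mixed derivatives of $U(x)-U(x')$ vanish. The resulting kernel is thus bounded by
$$C\tau\langle x-x'\rangle^{-n-1}\big[\mathbf 1(|x|\le2l)+\mathbf 1(|x'|\le2l)\big].$$
Schur's test bounds the operator norm by $C\tau$, and the Hilbert–Schmidt norm is at most $C\tau l^{n/2}$. Since $\min\{1,l^{n/2}\}\le l^\eta$, this proves (A.1) as a form bound on $C_0^\infty(\mathbb R^n)$, which is a core for $A$.

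Now write $u=(A-i\tau)r_\tau u$. By (A.1) and (3.4),
$$|\langle u,[U_L,\chi_c]u\rangle|\le C\tau\,l^\eta L^{-2\eta}\|wr_\tau u\|^2\le Cc^\eta L^{-\eta}\|u\|_*^2 .$$
Summation over $L$ completes the proof. ∎

*Proof of Lemma 4.1.* We first build a self-avoiding nearest neighbour path in $\mathbb Z^m$. For $j=1,2,\dots$, start at $(2j,0)$ and run row by row through all points of $\{2j\}\times\{0,\dots,j\}^{m-1}$. Then step into the layer $y_1=2j+1$, return to the axis by a shortest path in that layer, and step to $(2j+2,0)$.

Round off all corners in the same way. This gives a smooth unit speed curve $\gamma_0(\sigma)$, $\sigma\ge1$, with bounded derivatives of every positive order, such that
$$|\gamma_0(\sigma)|\asymp\sigma^{1/m},\qquad|\gamma_0(\sigma)-\gamma_0(\sigma')|\ge C^{-1}\min\{1,|\sigma-\sigma'|\}.$$

Let $\gamma$ be the image of $\gamma_0$ under $\mathcal F(y):=|y|^\beta y$, parametrized by arclength $s\ge1$. The map $\mathcal F$ satisfies
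$$|\partial^\alpha\mathcal F(y)|\le C_\alpha|y|^{1+\beta-|\alpha|},\qquad|\mathcal F(y)-\mathcal F(y')|\asymp(|y|+|y'|)^\beta|y-y'|.$$
Hence $ds/d\sigma\asymp\sigma^{\beta/m}$, so that $s\asymp\sigma^{1+\beta/m}$ and $ds/d\sigma\asymp s^\delta$. This gives $|\gamma(s)|\asymp s^a$. All $\sigma$-derivatives of $\mathcal F\circ\gamma_0$ of positive order are $O(s^\delta)$, so the chain rule gives the stated bounds on $\gamma^{(l)}$. We also obtain
$$|\gamma(s)-\gamma(s')|\ge C^{-1}\min\{s-s',\,s^\delta\},\qquad s>s'.$$

Suppose that the normal discs at $s>s'$ have a common point $y$. If $c_0$ is small, the last inequality forces $s-s'\le Cc_0s^\delta$. The curvature bound then makes $t\mapsto|y-\gamma(t)|^2$ strictly convex on $[s',s]$, again for $c_0$ small. This is impossible, since both endpoints are critical points. ∎

## References

[AH] S. Agmon and L. Hörmander, Asymptotic properties of solutions of differential equations with simple characteristics, *J. Analyse Math.* 30 (1976), 1–38.

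[BE] M. Sh. Birman and S. B. Entina, The stationary method in the abstract theory of scattering, *Math. USSR-Izv.* 1 (1967), 391–420.

[BY] M. Sh. Birman and D. R. Yafaev, On the trace-class method in potential scattering theory, *J. Soviet Math.* 56 (1991), 2285–2299.

[BKM] A. Boutet de Monvel, G. Kazantseva and M. Măntoiu, Some anisotropic Schrödinger operators without singular spectrum, *Helv. Phys. Acta* 69 (1996), 13–25.

[DP] S. De Bièvre and D. W. Pravica, Spectral analysis for optical fibres and stratified fluids I: The limiting absorption principle, *J. Funct. Anal.* 98 (1991), 404–436.

[E] V. Enss, Asymptotic completeness for quantum mechanical potential scattering I, *Comm. Math. Phys.* 61 (1978), 285–291.

[G] C. Gérard, A proof of the abstract limiting absorption principle by energy estimates, *J. Funct. Anal.* 254 (2008), 2707–2724.

[GN] C. Gérard and F. Nier, Scattering theory for the perturbations of periodic Schrödinger operators, *J. Math. Kyoto Univ.* 38 (1998), 595–634.

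[He] I. W. Herbst, Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$, *Comm. Math. Phys.* 53 (1977), 285–294.

[M] E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, *Comm. Math. Phys.* 78 (1981), 391–408.

[R] S. Richard, Some improvements in the method of the weakly conjugate operator, *Lett. Math. Phys.* 76 (2006), 27–36.

[So] A. Soffer, Monotonic local decay estimates, preprint (2011).

[T] R. Tiedra de Aldecoa, Time delay and short-range scattering in quantum waveguides, *Ann. Henri Poincaré* 7 (2006), 105–124.

[We] R. Weder, *Spectral and Scattering Theory for Wave Propagation in Perturbed Stratified Media*, Springer, 1991.

[Y1] D. R. Yafaev, On the break-down of completeness of wave operators in potential scattering, *Comm. Math. Phys.* 65 (1979), 167–179.

[Y2] D. R. Yafaev, Scattering theory: some old and new problems, *Doc. Math.*, Extra Vol. ICM III (1998), 87–96.

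[Y3] D. R. Yafaev, Lectures on scattering theory, arXiv:math/0403213.
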